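# The exact limits of the Yamada–Watanabe theorem: elliptic systems and mean-field equations

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the moduli of continuity $\rho$ that guarantee pathwise uniqueness for $dX=\Sigma(X)\,dB$ with uniformly elliptic $\Sigma$ in dimension $d\ge2$. The answer is exactly the 1971 condition $\int_0 r\rho(r)^{-2}dr=\infty$ of Watanabe and Yamada, so ellipticity gains nothing. When the condition fails, an explicit time-independent equation in the plane has no strong solution from any starting point. For every $\alpha<1$, the same failure occurs for an open dense set of isotropic elliptic $C^\alpha$ coefficients. For scalar McKean–Vlasov equations that are Lipschitz in the law, we show that the exact condition is $\int_0 dr/\rho(r)=\infty$. Finally, we construct a uniformly elliptic scalar mean-field model whose McKean–Vlasov equation is strongly well posed, while its $N$-particle system has no strong solution from the origin for any $N\ge3$.

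## 1. Introduction

A *modulus* is a continuous, nondecreasing, concave function $\rho$ on $[0,\infty)$ that vanishes exactly at $0$. A function $f$ *has modulus* $\rho$ if $|f(x)-f(y)|\le\rho(|x-y|)$. Matrices carry the operator norm. Consider
$$dX_t=\Sigma(X_t)\,dB_t,\qquad \Sigma:\mathbb R^d\to\mathbb R^{d\times d}.\tag{1}$$
For $d=1$, Yamada and Watanabe [YW] proved pathwise uniqueness when $\Sigma$ has a modulus with $\int_0^1\rho^{-2}=\infty$. This covers $\frac12$-Hölder coefficients, and their theorem also allows time dependence and a Lipschitz drift.

Bergerhausen, Nikolaev and Prömel [BNP] recently showed that this theorem does not survive a Lipschitz mean-field interaction. Their coefficient is degenerate, and they point to the role of non-degeneracy in known uniqueness results. We address two questions. Does non-degenerate noise restore the theorem for interacting equations? What exactly replaces it?

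Call $\Sigma$ *elliptic* if it is bounded and continuous and $\Sigma\Sigma^\top\ge cI$ for some $c>0$. Then (1) has a weak solution from every point, unique in law [SV, Chapter 7].

### Previous results

**Systems.** Watanabe and Yamada [WY] proved pathwise uniqueness in every dimension under
$$\int_0^1\frac{r\,dr}{\rho(r)^2}=\infty.\tag{2}$$
They (for $d\ge3$) and Swart [Sw] (for $d=2$) gave counterexamples slightly beyond (2). These use degenerate coefficients.

For elliptic $\Sigma$, there are strong existence theorems assuming one Sobolev derivative [Zh, CJ, Kr, BK]. Barlow [Ba] constructed elliptic $C^\alpha$ coefficients without strong solutions for every $\alpha<\frac12$. To our knowledge, no elliptic counterexample of the form (1) was known for $\alpha\ge\frac12$.

Related failures are known for Hölder vector fields driven by infinitely many Brownian motions (Le Jan–Raimond [LR]) and for additive noise with singular time-dependent drift (Hess-Childs–Rowan [HR], Luo–Zhao [LZ]). Formally, a Zvonkin transformation turns the drifts of [HR] into time-dependent Hölder diffusion coefficients. It gives neither an autonomous elliptic equation nor the critical modulus.

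**Mean-field equations.** Let $W_1$ be the Wasserstein distance on $\mathcal P_1(\mathbb R)$, and put $\|\mu\|_1=\int|y|\,\mu(dy)$. Consider the scalar equation
$$dX_t=b(X_t,\mu_t)\,dt+\sigma(X_t,\mu_t)\,dB_t,\qquad\mu_t=\operatorname{Law}(X_t),\quad X_0\in L^2,\tag{3}$$
where
$$\begin{aligned}|b(x,\mu)-b(y,\nu)|&\le L|x-y|+LW_1(\mu,\nu),\\ |\sigma(x,\mu)-\sigma(y,\nu)|&\le\rho(|x-y|)+LW_1(\mu,\nu).\end{aligned}\tag{4}$$
Solutions are required to have locally bounded first moments. The usual $L^2$ argument gives uniqueness under conditions of type (2); see Funaki [Fu]. By [BNP], uniqueness can fail for $\rho(r)=r^\alpha$ with $\frac12<\alpha<1$.

### New results

Say that (1) *splits at* $x$ if it has two solutions $X,Y$ on one filtered space, with the same Brownian motion and $X_0=Y_0=x$, such that $\inf\{t:X_t\ne Y_t\}=0$ almost surely.

If $\Sigma$ is elliptic, splitting implies that **there is no strong solution from $x$ on any interval $[0,T]$**. Indeed, $B=\int\Sigma(X)^{-1}dX$, so the joint law of $(X,B)$ is unique. If one solution were a function of $B$, every solution would be that same function of $B$.

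**Theorem 1 (the exact modulus for elliptic systems).** *Let $d\ge2$ and let $\rho$ be a modulus. Pathwise uniqueness holds for every elliptic $\Sigma$ with modulus $\rho$ if and only if (2) holds.*

*If (2) fails, there is a periodic $w:\mathbb R\to[\frac12,\frac32]$ with modulus $\rho$ such that*
$$dX^1_t=w(X^2_t)\,dB^1_t,\qquad dX^2_t=w(X^1_t)\,dB^2_t\tag{5}$$
*splits at every point of $\mathbb R^2$.*

The proof also shows that (5) splits everywhere for the Weierstrass function
$$w(x)=1+\tfrac14\sum_{j\ge1}2^{-\alpha j}\cos(2^jx)$$
whenever $\alpha<1$ is close enough to $1$. A modulus equal to $r\log(1/r)$ near $0$ gives a single counterexample lying in $C^\alpha$ for all $\alpha<1$. In particular, the derivative assumed in the Sobolev theory cannot be replaced by a fractional one.

Among isotropic coefficients, the failure is typical.

**Theorem 2 (generic failure).** *Let $d\ge2$ and $0<\alpha<1$. The set $\{s\in C_b^\alpha(\mathbb R^d):\inf s>0\}$, with the Hölder norm, has an open dense subset of functions $s$ for which $dX_t=s(X_t)\,dB_t$ splits at every point.*

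The next theorem settles the regularity question raised by [BNP].

**Theorem 3 (the exact modulus for McKean–Vlasov equations).** *Let $\rho$ be a modulus.*

*(a) If $\int_0^1dr/\rho(r)=\infty$, then every equation (3) satisfying (4) has a strong solution, and pathwise uniqueness and uniqueness in law hold.*

*(b) If $\int_0^1dr/\rho(r)<\infty$, both kinds of uniqueness fail for $X_0=0$, $b=0$ and $\sigma(x,\mu)=\rho(|x|\wedge1)+(\|\mu\|_1\wedge1)$.*

For $\rho(r)=r\log^\beta(1/r)$ near $0$, uniqueness is therefore guaranteed exactly when $\beta\le1$ for scalar McKean–Vlasov equations, and exactly when $\beta\le\frac12$ for elliptic systems.

Ellipticity does repair the Hölder McKean–Vlasov equation (compare [CF]). It does not repair the particle system, although each particle solves a scalar Yamada–Watanabe equation and the interaction is Lipschitz.

**Theorem 4 (elliptic particle systems).** *There is a function $\sigma:\mathbb R\times\mathcal P_1(\mathbb R)\to[\frac12,\frac32]$ such that, for every $\alpha\in(0,1)$,*
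$$|\sigma(x,\mu)-\sigma(y,\nu)|\le C_\alpha|x-y|^\alpha+4W_1(\mu,\nu),$$
*and the following hold.*

*(a) Equation (3) with $b=0$ has a strong solution, which is pathwise unique and unique in law.*

*(b) For every $N\ge3$, the system*
$$dX^j_t=\sigma\Big(X^j_t,\frac1N\sum_{l=1}^N\delta_{X^l_t}\Big)\,dB^j_t,\qquad1\le j\le N,\tag{6}$$
*splits at the origin. In particular, it has no strong solution from the origin.*

Theorem 4 makes no claim for $N=2$.

As in [Ba, LR], we study two solutions driven by the same noise. Each solution moves much faster than their difference, so the difference sees averaged coefficients. We choose the coefficients so that the averaged motion leaves $0$ in finite time.

## 2. Two tools

Let $\Sigma$ be elliptic. A *pair* consists of two solutions $X,Y$ of (1) on one filtered space, with the same Brownian motion and deterministic starting points. We write $Z=Y-X$.

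The triple $(X,Y,B)$ solves a martingale problem with bounded continuous coefficients. We use three standard consequences [SV, Chapter 6].

- Pairs exist from all starting points.
- Pairs with convergent starting points are tight, and their weak limits are pairs.
- On the canonical space, a pair restarted at a finite stopping time is, conditionally on the past, again a pair.

Our estimates hold for all pairs, so they may be applied conditionally after stopping times.

**Lemma 1.** *Let $(X^n,Y^n)$ be pairs whose starting points tend to $(x,x)$. Suppose that for all $T,\eta>0$ there is $R>0$ with*
$$\liminf_n\mathbb P\Big(\sup_{t\le T}|Z^n_t|\ge R\Big)\ge1-\eta.$$
*Then (1) splits at $x$.*

*Proof.* Take a weak limit along a subsequence. The displayed event is closed in path space, so the limit satisfies $\sup_{t\le T}|Z_t|>0$ almost surely, for every $T>0$. ∎

**Lemma 2 (averaging).** *Let $dX=G_t\,dB$ in $\mathbb R^d$ and $dS=H_t\,dB$ in $\mathbb R^m$. Let $\tau$ be an integrable stopping time and $A\ge\frac14I$ a constant symmetric matrix. Suppose that for $t<\tau$,*
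$$|G_t|\le2,\qquad|G_tG_t^\top-A|\le\eta,\qquad|H_t|\le q,\qquad S_t\in\mathcal K,$$
*where $q>0$ and $\mathcal K$ is closed. If $\psi:\mathcal K\to\mathbb C$ is bounded by $M_0$ and is $M_1$-Lipschitz, then for $k\in\mathbb R^d\setminus\{0\}$,*
$$\Big|\mathbb E\int_0^\tau e^{ik\cdot X_t}\psi(S_t)\,dt\Big|\le C_{d,m}\Big[\frac{M_0}{|k|^2}+\Big(\eta M_0+\frac{qM_1}{|k|}\Big)\mathbb E\tau\Big].$$

*Proof.* Extend $\psi$ to $\mathbb R^m$ with comparable bounds and mollify it at scale $h=q/|k|$. The result $\psi_h$ satisfies
$$|\psi_h-\psi|\le CM_1h,\qquad|\nabla\psi_h|\le CM_1,\qquad|\nabla^2\psi_h|\le CM_1/h.$$
The process $e^{ik\cdot X}\psi_h(S)$ is bounded by $CM_0$. Before $\tau$, its Itô drift is
$$-\tfrac12(k\cdot Ak)\,e^{ik\cdot X}\psi_h(S)+O\big(\eta|k|^2M_0+|k|qM_1+q^2M_1/h\big).$$
Integrate up to $\tau$, take expectations, and divide by $\frac12k\cdot Ak\ge|k|^2/8$. Replacing $\psi_h$ by $\psi$ costs at most $CM_1h\,\mathbb E\tau$. ∎

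## 3. Proof of Theorem 1

Sufficiency is the result of [WY]; we recall the argument. Let $Z_0=0$. The function $\Phi_\delta(u)=\int_0^u(\rho(\sqrt v)^2+\delta)^{-1}dv$ is concave, and the drift of $|Z|^2$ is at most $d\,\rho(|Z|)^2$. The Itô–Tanaka formula gives $\mathbb E\Phi_\delta(|Z_t|^2)\le d\cdot t$. Under (2), $\Phi_\delta(u)\uparrow\infty$ as $\delta\downarrow0$ for each $u>0$. Hence $Z_t=0$.

For necessity it suffices to construct (5), since for $d>2$ we can take $\Sigma(x)=\operatorname{diag}(w(x_2),w(x_1),1,\dots,1)$.

### 3.1 The coefficient

Let $\gamma_0\in(1,1.1]$ be the absolute constant chosen in §3.2. Fix $\gamma\in(1,\gamma_0]$, $\varepsilon\in(0,\frac14]$, and integers $1\le n_1<n_2<\cdots$ with
$$\sum_jn_j\gamma^{-2j}<\infty.\tag{7}$$
Put $k_j=2^{n_j}$ and
$$w(x)=1+\varepsilon\sum_{j\ge1}\frac{\gamma^j}{k_j}\cos(k_jx).$$
Then $\frac12\le w\le\frac32$. We shall show that (5) splits everywhere for every such $w$. The Weierstrass example is the case $n_j=j$, $\gamma=2^{1-\alpha}$.

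For $0<r\le1/k_1$, define
$$J=J(r)=\max\{j:k_jr\le1\},\qquad\Lambda=\Lambda(r)=\gamma^{J(r)}.$$
The function $\Lambda$ is nonincreasing and tends to infinity as $r\to0$. By (7),
$$\sum_{n\ge n_1}\Lambda(2^{-n})^{-2}=\sum_j(n_{j+1}-n_j)\gamma^{-2j}<\infty.\tag{8}$$
Moreover,
$$k_jr\le2^{j-J}\quad(j\le J),\qquad k_jr\ge2^{j-J-1}\quad(j>J).\tag{9}$$

Write $\delta(x,z)=w(x+z)-w(x)=\sum_j\delta_j(x,z)$, where
$$\delta_j(x,z)=\varepsilon\gamma^jk_j^{-1}\operatorname{Re}\big[e^{ik_jx}(e^{ik_jz}-1)\big].$$
From (9) and $\gamma^2\le2$ we get, for $|z|\le2r$,
$$|\delta_j(x,z)|\le4\varepsilon\Lambda r\,\gamma^{-|j-J|},\qquad|\delta(x,z)|\le C_\gamma\varepsilon\Lambda r.\tag{10}$$

**Matching the modulus.** Suppose (2) fails. The numbers $L_n=2^n\rho(2^{-n})$ are nondecreasing by concavity, and $\sum_nL_n^{-2}<\infty$. Put
$$m_j=\#\{n\ge0:L_n<\gamma^j\},\qquad n_j=m_j+j.$$
Then (7) holds, because
$$\sum_jm_j\gamma^{-2j}=\sum_n\ \sum_{j:\gamma^j>L_n}\gamma^{-2j}\le C_\gamma\sum_nL_n^{-2}.$$
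For $r\le1/k_1$ we have $\rho(r)/r\ge L_{n_J}\ge\gamma^J$, so $r\Lambda(r)\le\rho(r)$. Use (10) at distances up to $1/k_1$, and $|w-1|\le2\varepsilon$ at larger distances. This shows that $w$ has modulus $\rho$ when $\varepsilon$ is small.

### 3.2 A Lyapunov function for the averaged motion

For a pair of solutions of (5),
$$dZ^1=\delta(X^2,Z^2)\,dB^1,\qquad dZ^2=\delta(X^1,Z^1)\,dB^2.$$
The mean of $\delta(x,z)^2$ over a period in $x$ is
$$D(z)=\varepsilon^2\sum_j\gamma^{2j}k_j^{-2}(1-\cos k_jz).$$
Let $\Gamma=\sum_{j\le J}\gamma^{2j}$. Use $|1-\cos u-u^2/2|\le u^4/24$ for $j\le J$, and $1-\cos u\le2$ for $j>J$. With (9), this gives
$$\big|D(z)-\tfrac12\varepsilon^2\Gamma z^2\big|\le9\varepsilon^2\Lambda^2r^2\qquad(|z|\le2r).\tag{11}$$

On $\mathbb R^2\setminus\{0\}$ define
$$V(z)=\tfrac12\log(z_1^2+z_2^2)+\tfrac12\log(z_1^4+z_2^4).$$
Then $0\le3\log|z|-V(z)\le\frac12\log2$. Direct differentiation gives
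$$z_2^2\,\partial_1^2V+z_1^2\,\partial_2^2V=\frac{(z_1^2-z_2^2)^2}{|z|^4}+\frac{4z_1^2z_2^2}{z_1^4+z_2^4}\ge1.\tag{12}$$
On the annulus $\mathcal A_r=\{r/2\le|z|\le2r\}$ we have $|\partial_l^2V|\le C_0r^{-2}$ for $l=1,2$, with an absolute constant $C_0$. By (11) and (12), on $\mathcal A_r$,
$$D(z_2)\partial_1^2V+D(z_1)\partial_2^2V\ge\varepsilon^2\big(\tfrac12\Gamma-18C_0\Lambda^2\big).$$
As $r\to0$, $\Gamma/\Lambda^2\to(1-\gamma^{-2})^{-1}$. Choose $\gamma_0$ so that $(1-\gamma_0^{-2})^{-1}>36C_0+4$. Then, for all small $r$,
$$D(z_2)\partial_1^2V+D(z_1)\partial_2^2V\ge2\varepsilon^2\Lambda^2\quad\text{on }\mathcal A_r.\tag{13}$$
In the rest of this section, constants may depend on $w$.

### 3.3 One step of the true motion

**Lemma 3.** *There are $c>0$ and $r_0\in(0,1/k_1]$ with the following property. For any pair with $r=|Z_0|\in(0,r_0]$, the time*
$$\tau=\Lambda^{-2}\wedge\inf\big\{t:|Z_t|\notin(r/2,2r)\ \text{ or }\ |X_t-X_0|\ge\Lambda^{-1/2}\big\}$$
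*satisfies $\mathbb EV(Z_\tau)-V(Z_0)\ge c$.*

*Proof.* By (10) and Doob's inequality, $\mathbb P(\tau\le t\Lambda^{-2})\le Ct$ for $0<t<1$. Hence $\Lambda^2\mathbb E\tau\ge c'>0$. By Itô's formula and (13),
$$\mathbb EV(Z_\tau)-V(Z_0)\ge\varepsilon^2c'-|E_1|-|E_2|,$$
where
$$E_1=\mathbb E\int_0^\tau\big[\delta(X_t^2,Z_t^2)^2-D(Z_t^2)\big]\,\partial_1^2V(Z_t)\,dt$$
and $E_2$ is the same expression with the coordinates exchanged. It suffices to show that $E_1\to0$ as $r\to0$, uniformly over pairs.

Fix an integer $K$, and take $r$ so small that $J>K$. Let $\delta^K=\sum_{|j-J|\le K}\delta_j$, and let $D^K$ be the mean of $(\delta^K)^2$ in $x$. By (10), for $|z|\le 2r$,
$$|\delta^2-(\delta^K)^2|+|D-D^K|\le C\gamma^{-K}\Lambda^2r^2.$$
Since $\tau\le\Lambda^{-2}$, replacing $(\delta,D)$ by $(\delta^K,D^K)$ changes $E_1$ by at most $C\gamma^{-K}$.

Expand the square. The new integrand is a sum of at most $(4K+2)^2$ terms of the form
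$$e^{ikX^2_t}\,\psi(Z_t/r).$$
The zero frequency is cancelled by $D^K$. Each remaining $k$ is a nonzero integer multiple of $k_{J-K}$, so $|k|\ge2^{J-K}$. On $\mathcal A_1$, each $\psi$ has supremum and Lipschitz constant at most $C_K\Lambda^2$. To see this, note that each factor $\varepsilon\gamma^jk_j^{-1}(e^{\pm ik_jz_2}-1)$ is at most $C_K\Lambda r$ and has derivative at most $C_K\Lambda$, while $\partial_1^2V$ is homogeneous of degree $-2$.

Apply Lemma 2 with $S=Z/r$, $q=C\Lambda$ and $A=\Sigma\Sigma^\top(X_0)$. Since $w$ is uniformly continuous and $|X_t-X_0|\le\Lambda^{-1/2}$, we can take $\eta=\eta(r)\to0$. Each term contributes at most
$$C_K\Big(\frac{\Lambda^2}{k^2}+\eta(r)+\frac\Lambda{|k|}\Big).$$
This tends to $0$, because $\Lambda/|k|\le2^K(\gamma/2)^J$. Let $r\to0$ and then $K\to\infty$. ∎

### 3.4 Escape from the diagonal

Fix $R=2^{-n_*}\le r_0$ and a pair with $0<|Z_0|\le R$. Apply Lemma 3 repeatedly, obtaining times $0=\tau_0<\tau_1<\cdots$. Stop at the first index $M$ with $|Z_{\tau_M}|>R$.

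Each increment $\xi$ of $V(Z_{\tau_m})$ satisfies $|\xi|\le3$ and has conditional mean at least $c$. For a small fixed $p>0$, the conditional mean of $e^{-p\xi}$ is therefore at most $1-pc+9p^2=:1-\kappa<1$. So
$$U_m=e^{-pV(Z_{\tau_m})}\mathbf 1_{\{m<M\}}$$
satisfies $\mathbb E[U_{m+1}\mid\mathcal F_{\tau_m}]\le(1-\kappa)U_m$. For any stopping index $\nu$, it follows that
$$\mathbb E\Big[\sum_{m\ge\nu}U_m\,\Big|\,\mathcal F_{\tau_\nu}\Big]\le U_\nu/\kappa\quad\text{on }\{\nu<M\}.$$

For $m<M$, $U_m$ is comparable to $|Z_{\tau_m}|^{-3p}$. Taking $\nu=0$ shows that $M<\infty$ almost surely. Next let $\nu$ be the first $m<M$ with $2^{-n-1}<|Z_{\tau_m}|\le2^{-n}$. We find that the expected number of such $m$ is at most a constant independent of $n$. Each of these steps lasts at most $\Lambda(2^{-n})^{-2}$. Thus
$$\mathbb E\tau_M\le C\sum_{n\ge n_*}\Lambda(2^{-n})^{-2}.$$
The bound does not depend on the starting points, and by (8) it tends to $0$ as $R\to0$. Markov's inequality and Lemma 1 show that (5) splits at every point. ∎

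## 4. Proof of Theorem 2

Call $s\in C_b^\alpha(\mathbb R^d)$ *rough* if there are $c_0,K>0$ such that, for all $x$ and all $0<|z|\le1$, some $x'$ satisfies
$$|x'-x|\le K|z|,\qquad|s(x'+z)-s(x')|\ge c_0|z|^\alpha.\tag{14}$$
Roughness is preserved by perturbations of Hölder seminorm less than $c_0$, so it is an open condition.

**Rough functions are dense.** Choose $M>1$ with $\sum_{j\ge1}M^{-\alpha j}\le\frac18$, and put $r_n=M^{-n}$. If $|g_n|\le r_n^\alpha$ and $\operatorname{Lip}g_n\le r_n^{\alpha-1}$ for all $n$, then $\|\sum_{n\ge1}g_n\|_{C^\alpha}\le C_M$. This follows by splitting the sum at the scale $|x-y|$.

Given $s_0$ and $\varepsilon>0$, choose $\eta>0$ with $(\|s_0\|_{C^\alpha}+\varepsilon C_M)\eta^\alpha\le\varepsilon/4$. Let $e_1,\dots,e_p$ be an $\eta$-net in the shell $\{1\le|e|\le M\}$.

For each $n$, tile $\mathbb R^d$ by half-open cubes of side $3Mpr_n$. In each cube, choose distinct points $x_1,\dots,x_p$ of the lattice $3Mr_n\mathbb Z^d$. Let $g_n$ be the sum, over all chosen points, of the disjointly supported functions
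$$\pm r_n^\alpha\big(1-|x-x_l|/r_n\big)_+.$$
Then $g_n(x_l)=\pm r_n^\alpha$ and $g_n(x_l+r_ne_l)=0$. We can therefore choose the signs, by induction on $n$, so that $s_n=s_0+\varepsilon\sum_{j\le n}g_j$ satisfies
$$|s_n(x_l+r_ne_l)-s_n(x_l)|\ge\varepsilon r_n^\alpha$$
at every point chosen at level $n$.

Let $s=\lim s_n$, so that $\|s-s_0\|_{C^\alpha}\le\varepsilon C_M$. Given $x$ and $r_n\le|z|\le r_{n-1}$, choose $l$ with $|z-r_ne_l|\le\eta r_n$. Let $x'$ be the point $x_l$ in the cube containing $x$. Replacing $s_n$ by $s$ changes the displayed increment by at most $\varepsilon r_n^\alpha/4$. Replacing $r_ne_l$ by $z$ then changes it by at most the same amount. Hence $s$ is rough.

**Rough coefficients split.** Let $s$ be rough with $\inf s>0$. We first claim that every pair with $r=|Z_0|>0$ small satisfies
$$\mathbb E\int_0^{r^2}(s(Y_t)-s(X_t))^2dt\ge cr^{2+2\alpha}.\tag{15}$$
Take $x'$ from (14) for $(X_0,Z_0)$. By Hölder continuity, there is a fixed $\theta>0$ such that $|s(Y_t)-s(X_t)|\ge c_0r^\alpha/2$ whenever
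$$|X_t-x'|\le2\theta r,\qquad|Z_t-Z_0|\le\theta r.\tag{16}$$
For $t\in[r^2/2,r^2]$, the Gaussian vector $X_0+s(X_0)B_t$ lies within $\theta r$ of $x'$ with probability at least some fixed $p_0>0$. By the Itô isometry,
$$\mathbb E|X_t-X_0-s(X_0)B_t|^2\le Cr^{2+2\alpha}.$$
The same bound holds for $Y$, and hence $\mathbb E|Z_t-Z_0|^2\le Cr^{2+2\alpha}$. So (16) has probability at least $p_0-Cr^{2\alpha}$. This proves (15).

Let $\tau$ be the exit time of $|Z|$ from $(r/2,2r)$. Divide time into blocks of length $4r^2$, and let $\nu$ be the number of blocks that start before $\tau$. By (15), each such block adds at least $cr^{2+2\alpha}$ to the conditional mean of the quadratic variation $\langle Z\rangle$. Since $s$ is bounded,
$$cr^{2+2\alpha}\,\mathbb E\nu\le\mathbb E\langle Z\rangle_\tau+Cr^2\le C'r^2.$$
Therefore $\mathbb E\tau\le Cr^{2-2\alpha}$.

The drift of $\log|Z|$ is $(d-2)(s(Y)-s(X))^2/(2|Z|^2)\ge0$. Thus $|Z_\tau|=2r$ with probability at least $\frac12$.

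Now start with $|Z_0|=2^{-m}$, where $m>n_*$ and $n_*$ is large. Observe $|Z|$ whenever it doubles or halves, until it reaches $2^{-n_*}$. By the gambler's ruin estimate, each visit to $2^{-n}$ is the last one with conditional probability at least $1/(2(n-n_*))$. The expected total time is therefore at most
$$C\sum_{n>n_*}(n-n_*)2^{-(2-2\alpha)n}.$$
This tends to $0$ as $n_*\to\infty$, uniformly in $m$. Lemma 1 completes the proof. ∎

## 5. Proof of Theorem 3

We use two known facts.

*Weak existence.* If $b,\sigma$ are continuous on $\mathbb R\times\mathcal P_1(\mathbb R)$ and bounded by $C(1+|x|+\|\mu\|_1)$, then (3) has a weak solution. This is [HSS, Theorem 2.10]; its hypotheses are checked in [BNP, Appendix A].

*Freezing the law.* Suppose $\int_0^1\rho^{-2}=\infty$, and fix the flow $(\mu_t)$ of a weak solution. By [YW], the resulting ordinary SDE has a strong solution and is unique in law. That strong solution has flow $(\mu_t)$, so it solves (3). Thus every weak solution can be realized as a strong solution for a prescribed $(X_0,B)$.

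**(a)** By these facts, it suffices to prove pathwise uniqueness. Replace $\rho(r)$ by $\rho(r)+r$. The integral still diverges, since $\rho(r)\ge\rho(1)r$ on $[0,1]$. Now $\delta_n=\rho^{-1}(2^{-n})$ is well defined and $\delta_n\le2^{-n}$. Since $\int_{\delta_{n+1}}^{\delta_n}dr/\rho\le2^{n+1}\delta_n$,
$$\sum_n2^n\delta_n=\infty.\tag{17}$$

Let $X,Y$ be solutions with the same initial value and noise. The function $m(t)=\mathbb E|Y_t-X_t|$ is continuous and bounds the $W_1$ distance between their laws. Suppose $m\not\equiv0$. For large $n$, let $t_n$ be the first time at which $m=2^{-n}$.

Let $\varphi_n(z)=(z^2+\delta_n^2)/(2\delta_n)$ for $|z|\le\delta_n$, and $\varphi_n(z)=|z|$ otherwise. Then
$$|z|\le\varphi_n(z)\le|z|+\delta_n/2,\qquad|\varphi_n'|\le1,\qquad\varphi_n''=\delta_n^{-1}\mathbf 1_{\{|z|<\delta_n\}}.$$
On $[t_n,t_{n-1}]$ we have $m\le2^{1-n}$. Itô's formula for $\varphi_n(Y-X)$ and (4) give
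$$2^{1-n}\le2^{-n}+\frac{\delta_n}2+(t_{n-1}-t_n)\Big[4L\,2^{-n}+\frac{(1+2L)^24^{-n}}{2\delta_n}\Big].$$
Since $\delta_n\le2^{-n}$, this yields $t_{n-1}-t_n\ge c\,2^n\delta_n$. Summing over $n$ contradicts (17).

**(b)** The zero process is a solution. To find another, we adapt the spreading estimate of [BNP]. Put $S(u)=\int_0^1(\rho(z)+u)^{-2}dz$. By monotonicity and Fubini's theorem,
$$\sum_{j\ge0}2^{-j}S(2^{-j})\le2\int_0^1S(u)\,du\le2\int_0^1\frac{dz}{\rho(z)}<\infty.\tag{18}$$

For any solution, $m(t)=\mathbb E|X_t|$ is nondecreasing. We claim that for $0<u\le\frac14$,
$$m(t)\ge u\quad\Longrightarrow\quad m\big(t+16uS(u)\big)\ge2u.\tag{19}$$
Define $G$ by $G(0)=G'(0)=0$ and $G''(z)=2(\rho(|z|)+u)^{-2}$. Then $0\le G\le8uS(u)$ on $[-4u,4u]$. Let $\tau$ be the first time, not before $t$, at which $|X|\ge4u$. On $[t,\tau)$, the drift of $G(X)$ is at least $1$. Hence $\mathbb E(\tau-t)\le8uS(u)$, and so $\tau\le t+16uS(u)$ with probability at least $\frac12$. Optional sampling for the submartingale $|X|$ proves (19).

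Let $X^n$ be a solution started at $2^{-n}$, and put $T_k=16\sum_{j>k}2^{-j}S(2^{-j})$. Then $T_k\to0$ by (18), and (19) gives $\mathbb E|X^n_{T_k}|\ge2^{-k}$ for $n>k\ge1$.

The coefficient is bounded and continuous. So a subsequence of $X^n$ converges in law, together with its first absolute moments, to a solution $X$ started at $0$. It satisfies $\mathbb E|X_t|>0$ for every $t>0$. The zero solution lives on the same space, so both kinds of uniqueness fail. ∎

## 6. Proof of Theorem 4

Set
$$a_n=e^{-n^4},\qquad\varepsilon_n=e^{-n^{7/2}},\qquad R_n=e^{-n^2}.$$
Let $\zeta:\mathbb R\to[0,1]$ be $1$-Lipschitz, supported in $[1,4]$, and equal to $1$ on $[2,3]$. Define
$$\sigma(x,\mu)=1+\sum_{n\ge2}a_n\,\zeta\Big(\frac{\|\mu\|_1}{R_n}\Big)\Big[\cos\frac{x}{a_n\varepsilon_n}+\int\cos\frac y{a_n}\,\mu(dy)\Big].\tag{20}$$
For each $\mu$, at most one term is nonzero. Hence $|\sigma-1|<10^{-6}$. The $n$th term has $\alpha$-Hölder seminorm in $x$ at most $2a_n^{1-\alpha}\varepsilon_n^{-\alpha}$, which is bounded in $n$ for each $\alpha<1$. Its $W_1$-Lipschitz constant is at most $1+2a_n/R_n\le2$. This proves the stated regularity.

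### 6.1 The McKean–Vlasov equation

This part is a standard heat kernel argument. Let $(\mu_t)$ and $(\nu_t)$ be the flows of two solutions with the same initial law. Since $W_1(\mu_s,\mu_t)\le C|t-s|^{1/2}$, the coefficient $A(s,x)=\sigma(x,\mu_s)^2$ is Hölder continuous. It is also bounded above and away from zero. On a bounded time interval, the fundamental solution of $\partial_s+\frac12A\partial_x^2$ therefore satisfies [LSU, Chapter IV, §13]
$$|\partial_x^2p(s,x;t,y)|\le C(t-s)^{-3/2}e^{-c|x-y|^2/(t-s)}.$$

Let $f$ be bounded and $1$-Lipschitz, and put $u(s,x)=\int p(s,x;t,y)f(y)\,dy$. Since $\int\partial_x^2p\,dy=0$, we have $|\partial_x^2u|\le C(t-s)^{-1/2}$. Apply Itô's formula to $u$ along both solutions and take the supremum over $f$. This gives
$$W_1(\mu_t,\nu_t)\le C\int_0^t(t-s)^{-1/2}W_1(\mu_s,\nu_s)\,ds.$$
By Gronwall's lemma, $\mu=\nu$. Part (a) now follows from [YW] and the two facts at the start of Section 5.

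### 6.2 Homogenization at one scale

Fix $N\ge3$. Constants may depend on $N$, and $n$ is large. For $x\in\mathbb R^N$ put
$$[x]=\frac1N\sum_j|x_j|,\qquad\zeta_n(x)=\zeta([x]/R_n),\qquad r_n=e^{-n(n+1)}.$$
The function $[x]$ is $1$-Lipschitz, and $|x|/N\le[x]\le|x|$. Also $r_n=e^{-n}R_n$ and $r_{n-1}=e^nR_n$.

Abbreviate $a=a_n$, $\varepsilon=\varepsilon_n$, $R=R_n$. For a pair of solutions of (6), put $U=Z/a$. Let $\tau$ be the exit time of $(X,U)$ from
$$\mathcal O_n=\big\{(x,u):e^{-n/2}r_n<|x|<r_{n-1},\ \ e^{-6n^3}<|u|<1\big\}.$$
Itô's formula for $|X|^2$ gives $\mathbb E\tau\le r_{n-1}^2$.

Before $\tau$, both $[X]$ and $[Y]$ lie in $(4R_{n+1},R_{n-1})$, so only the $n$th term of (20) acts. Thus $dU^j=H_j\,dB^j$, where
$$H_j=\zeta_n(Y)g_j(Y)-\zeta_n(X)g_j(X),\qquad g_j(x)=\cos\frac{x_j}{a\varepsilon}+\frac1N\sum_l\cos\frac{x_l}a.$$
In particular, $|H_j|\le4$. Define
$$\theta(u)=N^{-2}\sum_l(1-\cos u_l),\qquad\bar D(u)=\sqrt{\theta(u)(\theta(u)+2)}.$$
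For $|u|\le1$ we have $\theta(u)\ge c|u|^2$ and $\bar D(u)\ge c|u|$.

The Lipschitz interaction alone would give $U$ an averaged variance $\theta(U)$, of order $|U|^2$. The next lemma shows that the Hölder term amplifies this to $\bar D(U)$, of order $|U|$. Its proof uses the corrector method of periodic homogenization [BLP].

**Lemma 4.** *Let $f(u)=|u|$ or $f(u)=|u|^{-1/2}$. For large $n$, every pair started in $\mathcal O_n$ and every stopping time $\tau'\le\tau$ satisfy*
$$\Big|\mathbb Ef(U_{\tau'})-f(U_0)-\frac12\mathbb E\int_0^{\tau'}\zeta_n(X_t)^2\,\bar D(U_t)\,\Delta f(U_t)\,dt\Big|\le e^{-n^3}.$$

*Proof.* Write $P$ for a bound of the form $e^{Cn^3}$, where $C$ may change from line to line. Both $\varepsilon P$ and $aP/\varepsilon$ are $o(e^{-n^3})$. All estimates below hold on the closure of $\mathcal O_n$. There $1/\theta$ and the derivatives of $f$ up to order five are at most $P$.

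*The corrector.* We have
$$\frac1{2\pi}\int_0^{2\pi}\frac{dv}{1-\cos v+\theta(u)}=\frac1{\bar D(u)}.$$
So there is a smooth function $\chi(v,u)$, $2\pi$-periodic and of mean zero in $v$, with
$$\partial_v^2\chi=\frac{\bar D(u)}{1-\cos v+\theta(u)}-1.$$
Its derivatives up to order three are bounded by constant multiples of fixed powers of $1/\theta$, and hence by $P$. Set
$$F(u)=f(u)+\varepsilon^2\sum_j\chi(u_j/\varepsilon,u)\,\partial_j^2f(u).$$
Then $|F-f|\le\varepsilon^2P$ and
$$\partial_j^2F=\big(1+\partial_v^2\chi(u_j/\varepsilon,u)\big)\partial_j^2f+O(\varepsilon P).$$
Also $|\partial_j^2F|\le P$ and $|\nabla\partial_j^2F|\le P/\varepsilon$. With $D_j(u)=1-\cos(u_j/\varepsilon)+\theta(u)$, we obtain
$$\sum_jD_j\,\partial_j^2F=\bar D\,\Delta f+O(\varepsilon P).\tag{21}$$

*Averaging over $X$.* Since $|\zeta_n(Y)-\zeta_n(X)|\le a/R$, we have $H_j^2=\zeta_n(X)^2h_j(X,U)^2+O(a/R)$, where
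$$\begin{aligned}h_j(x,u)&=g_j(x+au)-g_j(x)\\&=\operatorname{Re}\Big[e^{ix_j/(a\varepsilon)}(e^{iu_j/\varepsilon}-1)+\frac1N\sum_le^{ix_l/a}(e^{iu_l}-1)\Big].\end{aligned}$$
Expanding the square gives
$$h_j(x,u)^2=D_j(u)+\sum_ke^{ik\cdot x}\psi_{j,k}(u).$$
The sum has at most $C$ terms, and all its frequencies satisfy $|k|\ge1/a$. Each $\psi_{j,k}$ is bounded by $C$ and is $C/\varepsilon$-Lipschitz.

Apply Lemma 2 to the function $\zeta_n(x)^2\psi_{j,k}(u)\partial_j^2F(u)$, with
$$S=(X,U),\quad A=I,\quad\eta=Ca,\quad q=C,\quad M_0=P,\quad M_1=P/\varepsilon.$$
Each oscillating term contributes $O(aP/\varepsilon)$. Itô's formula therefore gives
$$\mathbb EF(U_{\tau'})-F(U_0)=\frac12\mathbb E\int_0^{\tau'}\zeta_n(X_t)^2\sum_j(D_j\,\partial_j^2F)(U_t)\,dt+O(aP/\varepsilon).$$
Now use (21) and $|F-f|\le\varepsilon^2P$. ∎

### 6.3 From one scale to the next

Let
$$\mathcal G_n=\big\{(x,y):|x|=r_n,\ \ R_{n+1}^4a_{n+1}\le|y-x|\le a_{n+1}\big\}.$$

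**Lemma 5.** *For large $n$, a pair started in $\mathcal G_n$ lies in $\mathcal G_{n-1}$ when $|X|$ first reaches $r_{n-1}$, with probability at least $1-Ce^{-n/4}$.*

*Proof.* Initially $e^{-5n^3}\le|U_0|\le e^{-4n^3}$, so $(X_0,U_0)\in\mathcal O_n$. It suffices to show that $|X_\tau|=r_{n-1}$ and $|U_\tau|\ge R^4$ with the stated probability. Since $N\ge3$,
$$\Delta|u|^{-1/2}=-\tfrac12\big(N-\tfrac52\big)|u|^{-5/2}\le0,\qquad\bar D(u)\,\Delta|u|\ge c\quad(0<|u|\le1).\tag{22}$$

*Step 1: the exit occurs at $|X|=r_{n-1}$.* The diffusion matrix $Q$ of $X$ has eigenvalues in $[0.99,1.01]$, so $\operatorname{tr}Q\ge\frac52|Q|$. Hence $|X|^{-1/2}$ is a supermartingale up to $\tau$, and
$$\mathbb P\big(|X_\tau|=e^{-n/2}r_n\big)\le e^{-n/4}.$$
Since $|H_j|\le4$, we have $\mathbb P(|U_\tau|=1)\le C\,\mathbb E\tau\le Cr_{n-1}^2$. Lemma 4 with $f=|u|^{-1/2}$, together with (22), gives
$$\mathbb P\big(|U_\tau|=e^{-6n^3}\big)\le e^{-3n^3}\big(e^{5n^3/2}+1\big).$$
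So $|X_\tau|=r_{n-1}$ outside an event of probability at most $Ce^{-n/4}$.

*Step 2: the interaction acts for long enough.* Put $I_t=\int_0^t\zeta_n(X_s)^2ds$. If $|X_\tau|=r_{n-1}$, then $[X]$ travels from below $R$ to above $4R$ by time $\tau$. After $[X]$ first reaches $5R/2$, we have $\zeta_n(X)=1$ until $X$ has moved a further distance $R/2$. By Doob's inequality,
$$\mathbb P\big(|X_\tau|=r_{n-1},\ I_\tau<e^{-n}R^2\big)\le Ce^{-n}.$$

*Step 3: $|U|$ reaches $R^3$.* Let $\tau_1$ be the first time at which $|U|=R^3$; note that $|U_0|<R^3$. Lemma 4 with $f=|u|$, together with (22), gives $\mathbb EI_{\tau\wedge\tau_1}\le CR^3$. Hence
$$\mathbb P\big(\tau\le\tau_1,\ I_\tau\ge e^{-n}R^2\big)\le Ce^nR.$$

*Step 4: $|U|$ does not fall back.* On $\{\tau_1<\tau\}$, restart at $\tau_1$ and apply Lemma 4 with $f=|u|^{-1/2}$. The conditional probability that $|U|$ falls to $R^4$ by time $\tau$ is at most $R^2(R^{-3/2}+1)\le2R^{1/2}$.

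Adding the exceptional probabilities proves the lemma. ∎

To finish, start a pair in $\mathcal G_n$. These starting points tend to $(0,0)$ as $n\to\infty$. Fix a large $k<n$ and apply Lemma 5 at the scales $n,n-1,\dots,k+1$. With probability at least $1-Ce^{-k/4}$, the pair lies in $\mathcal G_k$ when $|X|$ first reaches $r_k$. That hitting time has mean at most $r_k^2$. Therefore
$$\mathbb P\Big(\sup_{t\le T}|Z_t|\ge R_{k+1}^4a_{k+1}\Big)\ge1-Ce^{-k/4}-\frac{r_k^2}T,$$
uniformly in $n>k$. By Lemma 1, the system (6) splits at the origin. ∎

## References

[Ba] M. T. Barlow, *One dimensional stochastic differential equations with no strong solution*, J. London Math. Soc. 26 (1982), 335–347.

[BK] S. E. Boutiah, D. Kinzebulatov, *Strong solutions of SDEs with critical discontinuities in diffusion coefficients*, arXiv:2608.28528.

[BLP] A. Bensoussan, J.-L. Lions, G. Papanicolaou, *Asymptotic Analysis for Periodic Structures*, North-Holland, 1978.

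[BNP] M. Bergerhausen, P. Nikolaev, D. J. Prömel, *Non-uniqueness for McKean–Vlasov SDEs with Hölder diffusion coefficients*, arXiv:2610.15017.

[CF] P.-E. Chaudru de Raynal, N. Frikha, *Well-posedness for some non-linear diffusion processes and related PDE on the Wasserstein space*, arXiv:1811.06904.

[CJ] N. Champagnat, P.-E. Jabin, *Strong solutions to stochastic differential equations with rough coefficients*, Ann. Probab. 46 (2018).

[Fu] T. Funaki, *A certain class of diffusion processes associated with nonlinear parabolic equations*, Z. Wahrsch. Verw. Gebiete 67 (1984).

[HR] E. Hess-Childs, K. Rowan, *Sharp pathwise nonuniqueness for additive SDEs*, arXiv:2604.23883.

[HSS] W. Hammersley, D. Šiška, Ł. Szpruch, *McKean–Vlasov SDEs under measure dependent Lyapunov conditions*, Ann. Inst. Henri Poincaré Probab. Stat. 57 (2021).

[Kr] N. V. Krylov, *On strong solutions of Itô's equations with $\sigma\in W^1_d$ and $b\in L_d$*, Ann. Probab. 49 (2021).

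[LR] Y. Le Jan, O. Raimond, *Integration of Brownian vector fields*, Ann. Probab. 30 (2002).

[LSU] O. A. Ladyženskaja, V. A. Solonnikov, N. N. Ural'ceva, *Linear and Quasilinear Equations of Parabolic Type*, AMS, 1968.

[LZ] D. Luo, G. Zhao, *Strong solvability and its failure for critical SDEs*, arXiv:2610.41128.

[SV] D. W. Stroock, S. R. S. Varadhan, *Multidimensional Diffusion Processes*, Springer, 1979.

[Sw] J. M. Swart, *A 2-dimensional SDE whose solutions are not unique*, Electron. Commun. Probab. 6 (2001), 67–71.

[WY] S. Watanabe, T. Yamada, *On the uniqueness of solutions of stochastic differential equations II*, J. Math. Kyoto Univ. 11 (1971), 553–563.

[YW] T. Yamada, S. Watanabe, *On the uniqueness of solutions of stochastic differential equations*, J. Math. Kyoto Univ. 11 (1971), 155–167.

[Zh] X. Zhang, *Stochastic homeomorphism flows of SDEs with singular drifts and Sobolev diffusion coefficients*, Electron. J. Probab. 16 (2011).
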